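\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\LL}{\operatorname{LL}}
\allowdisplaybreaks[2]

\begin{document}

\title[Normal approximation for the number of components]{Quantitative normal approximation for the number of components of an arbitrary random graph with independent edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the number of connected components of a random graph on $n$ vertices whose edges are present independently, with arbitrary probabilities, and let $\sigma^2=\Var K$. We prove that the standardized law of $K$ is within Wasserstein distance $C(\log\log n)^2/\sigma$ of a Gaussian, with an absolute constant $C$. No graph admits a rate better than $1/\sigma$. For bounded expected degrees we also obtain a Berry--Esseen bound and a local limit theorem. In particular, for bond percolation in a box of side $R$ in $\mathbb{Z}^d$ the Kolmogorov error is $O(R^{-d/2}\log\log R)$ in every dimension, uniformly across the critical point. At criticality its order is exactly $R^{-d/2}$ for $d=2$ and $d\geq 11$; the earlier bound was $R^{-1/6+o(1)}$. The proof combines Stein's method with a multilevel decomposition in which the range of dependence is the random size of a cluster.
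\end{abstract}

\maketitle

\section{Introduction}

For sums of locally dependent random variables, Stein's method \cite{Stein,CGS} gives error bounds of the same order as for independent sums. Its perturbative and Malliavin versions \cite{Chatterjee,PSTU,LPS} do so for nonlinear functionals of independent variables or of a Poisson process, as long as the effect of a single input can be localized with good tail bounds.

Fischer \cite{Fischer} showed that the optimal rate survives, up to logarithms, under much weaker locality. He sorts the summands into dyadic levels according to their range of dependence. Square-root cancellation inside each dependency neighborhood then makes every level contribute equally to the error in Stein's method, and the highest levels are handled by a separate, cruder estimate. His applications are in stochastic homogenization.

Here we study a problem in which the dependency ranges are random and nothing is assumed about their tails: counting the connected components of a random graph. We determine the rate of normal approximation, up to iterated logarithms, for \emph{every} random graph with independent edges.

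\subsection{Cluster counts in percolation}

Consider bond percolation with parameter $p$ in a box of side $R$ in $\mathbb{Z}^d$, and let $K$ be the number of clusters. Cox and Grimmett \cite{CoxGrimmett} studied the central limit theorem for $K$ away from the critical point $p_c$. Martingale arguments of Zhang \cite{Zhang} and Penrose \cite{Penrose} cover all $p$, without a rate. Qualitative theorems are also available for sparse Erd\H{o}s--R\'enyi graphs \cite{Pittel} and, recently, for quasi-transitive graphs of subexponential growth \cite{AMC}.

The best rate at $p_c$ that we know of is due to Chatterjee and Sen. Applied to edge weights in $\{0,1\}$, for which the minimal spanning tree has weight $K-1$, their result \cite[Theorem~2.4]{ChatterjeeSen} gives the error $R^{-d/2+o(1)}$ for fixed $p\neq p_c$, but only $(\log R)^{1/4}R^{-1/6}$ at $p_c$. They raise the question of the optimal rate, consider it probably very difficult, and relate it to improving the bounds on two-arm probabilities \cite[Remark~2.5]{ChatterjeeSen}. The two-scale bounds of \cite{LRPY}, which treat a continuum analogue, likewise rest on estimates of stabilization. We show that for the cluster count the exponent is $d/2$ in every dimension, and we use no arm estimates to do so.

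To see the multilevel structure, write $K=\sum_x 1/|\cC(x)|$, where $\cC(x)$ is the cluster of $x$. A vertex whose cluster has size about $2^m$ contributes $2^{-m}$. This contribution is determined by about $2^m$ edge variables, whose centered sum is of order $2^{m/2}$. The third-order term in Stein's method should therefore be of size $2^{-m}(2^{m/2})^2=1$ per vertex on every level, which is the balance found in \cite{Fischer}. Adding up the levels would cost a factor $\log n$. Since each vertex lies on only one level, we pay only the logarithm of the number of levels.

For graphs of unbounded degree a second hierarchy is needed. We insert the edges at random times in $[0,1]$ and decompose dyadically in the distance to the final time. Only $O(\log\log n)$ of these levels require the fine estimate, and all the others are bounded together.

The theorems of \cite{Fischer} assume deterministic dependency neighborhoods, whereas ours are random. Several of our ingredients have a history. The centered edge sum of a cluster was used by Kesten \cite{Kesten} to differentiate the mean number of clusters twice in the plane. It is also the basis of the uniqueness proof of Aizenman, Kesten, and Newman \cite{AKN} and of its quantitative forms \cite{Cerf,Hutchcroft}. We estimate it by the method of mixtures for self-normalized martingales \cite{PKL,BercuTouati}. Our use of monotonicity is in the spirit of Newman's covariance inequality \cite{Newman}, and the contraction of edges in time is in the spirit of Karger's work on network reliability \cite{Karger}. Extracting a sum of independent Bernoulli variables to obtain local estimates follows \cite{PenrosePeres,RollinRoss}.

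{\bf Notation.}
We set $\LL(r):=\log\log(16+r)\geq 1$ for $r\geq 0$. The letters $C,c$ denote positive constants that may change from line to line and are absolute unless a dependence is indicated. For $g:\mathbb{Z}\rightarrow\mathbb{R}$ we write $\nabla g(k):=g(k)-g(k-1)$. By $\mathcal{N}$ we denote a standard Gaussian variable. A \emph{cluster} is the vertex set of a connected component of the open subgraph; isolated vertices count as clusters. For a set of vertices $U$, we let $\cC(U)$ be the union of the clusters meeting $U$ and $E(U)$ the set of edges with at least one endpoint in $U$.

\section{Main Results}

Our first result requires only the independence of the edges, and the second one adds a bound on the expected degrees.
\begin{itemize}
\item[(A)] $(V,E)$ is a finite graph with $n$ vertices and no loops; parallel edges are allowed. Each edge $e$ is open with probability $p_e\in[0,1]$, independently of the others. The number $K$ of clusters has variance $\sigma^2>0$.
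\item[(B)] In addition to (A), there is $\Delta\geq 1$ such that $\sum_{e\ni x}\log\frac{1}{1-p_e}\leq\Delta$ for all $x\in V$.
\end{itemize}

\begin{definition}
With $\hat K:=(K-\E K)/\sigma$, we set
\begin{align*}
\mathcal{W}_1:=\sup_{\operatorname{Lip}(\phi)\leq 1}\big|\E\phi(\hat K)-\E\phi(\mathcal{N})\big|,
\qquad
\mathcal{D}:=\sup_{r\in\mathbb{R}}\big|\Prob[\hat K\leq r]-\Prob[\mathcal{N}\leq r]\big|.
\end{align*}
\end{definition}

Because $K$ is an integer, every graph with $\sigma\geq1$ satisfies
\begin{align}
\label{LowerBound}
\mathcal{W}_1\geq c/\sigma\qquad\text{and}\qquad\mathcal{D}\geq c/\sigma.
\end{align}
For the first bound, take for $\phi$ the distance to the lattice $(\mathbb{Z}-\E K)/\sigma$. For the second, note that by Chebyshev's inequality $K$ has an atom of mass at least $3/(20\sigma)$. The first lower bound turns out to be almost attained by every graph.

\begin{theorem}
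\label{TheoremGeneral}
There is an absolute constant $C$ such that under (A)
\begin{align*}
\mathcal{W}_1\leq C\,\frac{\LL(n)\,\LL(n/\sigma^2)}{\sigma}.
\end{align*}
\end{theorem}

Thus the number of components of any sequence of random graphs with independent edges is asymptotically Gaussian as soon as $\sigma/(\log\log n)^2\rightarrow\infty$, while $\sigma\rightarrow\infty$ is necessary. Geometry, degrees, and phase transitions play no role.

Under (B) we can also control the distribution function and the individual atoms.

\begin{theorem}
\label{TheoremBounded}
Assume (B), and set
\begin{align*}
\mu:=\sum_{e\in E}\log\frac{1}{1-p_e},\qquad
\mathcal{L}:=\max_{x\in V}\E\big[\LL(|\cC(x)|)\big]\leq\LL(n).
\end{align*}
Then $\exp(-2\Delta)\mu\leq\sigma^2\leq\mu$ and
\begin{align}
\label{BerryEsseen}
\mathcal{W}_1+\mathcal{D}&\leq C(\Delta)\frac{\mathcal{L}}{\sigma},
\\
\label{LocalLimit}
\sup_{k\in\mathbb{Z}}\bigg|\sigma\Prob[K=k]-\frac{1}{\sqrt{2\pi}}\exp\Big(-\frac{(k-\E K)^2}{2\sigma^2}\Big)\bigg|
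&\leq C(\Delta)\frac{\mathcal{L}\log(2+\sigma)}{\sigma}.
\end{align}
\end{theorem}

This covers, among others, percolation on all graphs of bounded degree, sparse inhomogeneous random graphs with bounded kernel, and the hypercube with $p$ of the order of the inverse dimension, in each case including the critical window. For the lattice it reads as follows.

\begin{corollary}
\label{CorollaryLattice}
Let $d\geq2$, $R\in\mathbb{N}$, and $0<\varepsilon<\frac12$. Consider bond percolation on $[-R,R]^d\cap\mathbb{Z}^d$ with parameter $p\in[\varepsilon,1-\varepsilon]$. Then
\begin{align*}
\mathcal{W}_1+\mathcal{D}\leq C(d,\varepsilon)R^{-d/2}\LL(R).
\end{align*}
If the cluster of the origin in critical percolation on $\mathbb{Z}^d$ satisfies $\E_{p_c}[\LL(|\cC(0)|)]<\infty$, the factor $\LL(R)$ may be omitted for all $p\in[\varepsilon,p_c]$. In particular, for $d=2$ and for $d\geq11$ both $\mathcal{W}_1$ and $\mathcal{D}$ are of exact order $R^{-d/2}$ at $p=p_c$ as $R\rightarrow\infty$.
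\end{corollary}

We do not know whether the iterated logarithms can be removed in general. For $3\leq d\leq10$, any bound $\Prob_{p_c}[|\cC(0)|\geq k]\leq C(\log\log k)^{-1-\delta}$ would remove them at $p_c$. The recently announced absence of percolation at criticality \cite{OpenAI}, which we do not use, does not by itself imply such a bound. Under (A) alone we obtain for $\mathcal{D}$ only the standard consequence $\mathcal{D}\leq2\sqrt{\mathcal{W}_1}$.

\section{Normal Approximation in Terms of Contacts between Clusters}
\label{SectionAbstract}

In this section we reduce normal approximation to a bound on how much two different clusters touch each other.

Contracting the edges with $p_e=1$ and deleting the resulting loops preserves $K$ and does not increase $n$. We may therefore assume that all the rates $c_e:=\log\frac{1}{1-p_e}$ are finite. Let $\eta$ be a Poisson process on $E\times[0,1]$ with intensity $c_e\,dt$, and let $N_e$ be its number of points on $e$. We declare $e$ open if $N_e\geq1$.

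The points with time at most $t$ generate a $\sigma$-field $\F_t$ and a random graph. We call the clusters of this graph \emph{$t$-clusters} and denote their number by $K_t$, so that $K=K_1$. We introduce the following indicators, both referring to time $1$:
\begin{itemize}
\item $\chi_e=1$ if the endpoints of $e$ lie in different clusters;
\item $\chi_{ef}=1$ if $e$ and $f$ join the same pair of different clusters (so $\chi_{ee}=\chi_e$).
\end{itemize}
Set $q_e(t):=\E[\chi_e|\F_t]$ and $q_{ef}(t):=\E[\chi_{ef}|\F_t]$, using the versions obtained by integrating out the points after time $t$. The operator $D_{e,t}F:=F(\eta+\delta_{(e,t)})-F(\eta)$ then satisfies
\begin{align}
\label{Differences}
D_{e,t}K=-\chi_e,\qquad D_{f,t}\chi_e=-\chi_{ef},\qquad D_{f,t}q_e(s)=-\one_{t\leq s}\,q_{ef}(s).
\end{align}

For a vector of weights $w=(w_e)_{e\in E}$ we define the \emph{contact form}
\begin{align}
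\label{ContactForm}
Q(w):=\sum_{e,f\in E}c_ec_fw_ew_f\chi_{ef}
=\sum_{\{S,S'\}}\Big(\sum_{e\text{ joins }S\text{ and }S'}c_ew_e\Big)^2,
\end{align}
where the last sum runs over unordered pairs of different clusters. Hence $\|w\|_*:=\E[Q(w)]^{1/2}$ is a seminorm on bounded random weights, and it is monotone on nonnegative weights.

\begin{theorem}
\label{TheoremAbstract}
Let $\nu(t):=\sum_ec_e\E[q_e(t)^2]$ and $\bar q_e:=\int_0^1q_e(t)\,dt$. Then $\nu$ is nondecreasing, $\sigma^2=\int_0^1\nu(t)\,dt$, and
\begin{align}
\label{AbstractW}
\mathcal{W}_1&\leq\frac1\sigma+\frac{4\|\bar q\|_*^2}{\sigma^3},
\\
\label{AbstractD}
\mathcal{D}&\leq2\sup_k\Prob[K=k]+\frac{4}{\sigma^2}\sup_k\sum_{e,f}c_ec_f\int_0^1\E\big[q_{ef}(t)\one_{K=k}\big]\,dt.
\end{align}
\end{theorem}

Two remarks may clarify the role of this theorem.
\begin{itemize}
\item We never estimate the variance of the Stein kernel $\Gamma$ constructed below. That would lead to third powers of the contact rates in \eqref{ContactForm}. The signs in \eqref{Differences} allow us to work with squares.
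\item These signs alone do not imply a central limit theorem. If $B$ is binomial with parameters $2k$ and $\frac12$, then $(k-B)_+$ has first and second differences of the same kind but is not asymptotically Gaussian. The graph structure enters in Section~\ref{SectionMultilevel}.
\end{itemize}

The proof uses two standard facts. The first is the covariance identity associated with the Clark--Ocone formula \cite{Wu,LastPenrose}.

\begin{lemma}
\label{LemmaCovariance}
For bounded measurable functions $F,G$ of $\eta$ we have
\begin{align*}
\Cov[F,G]=\sum_ec_e\int_0^1\E\big[\E[D_{e,t}F|\F_t]\,D_{e,t}G\big]\,dt.
\end{align*}
\end{lemma}

The second concerns Stein's equation, see \cite[Lemmas~2.3 and~2.4]{CGS}.

\begin{lemma}
\label{LemmaStein}
Consider the equation $\psi'(z)-z\psi(z)=\phi(z)-\E\phi(\mathcal{N})$.
\begin{itemize}
\item[a)] If $\phi$ is $1$-Lipschitz, there is a solution for which $\psi'$ is $2$-Lipschitz.
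\item[b)] If $\phi=\one_{(-\infty,r]}$, there is an absolutely continuous solution for which $z\psi(z)$ is increasing with total increase at most $1$. Thus $\psi'$, defined everywhere by the equation, has total variation at most $2$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{TheoremAbstract}]
{\bf Step 1: A Stein kernel.}
For any $g:\mathbb{Z}\rightarrow\mathbb{R}$ we have $D_{e,t}g(K)=-\chi_e\nabla g(K)$. Lemma~\ref{LemmaCovariance} gives
\begin{align}
\label{Kernel}
\Cov[K,g(K)]=\E[\Gamma\,\nabla g(K)],\qquad\Gamma:=\sum_ec_e\chi_e\bar q_e.
\end{align}
Taking $g(k)=k$, we get $\sigma^2=\E\Gamma=\int_0^1\nu$. The function $\nu$ is nondecreasing because each $q_e$ is a martingale.

{\bf Step 2: Covariances of the kernel.}
Both $\chi_e$ and $q_e(s)$ are nonnegative and decrease when a point is added. By \eqref{Differences}, the quantity $\Theta_{f,t}:=-D_{f,t}\Gamma$ therefore satisfies
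\begin{align}
\label{BoundTheta}
0\leq\Theta_{f,t}\leq\sum_ec_e\int_0^1\big(\chi_{ef}\,q_e(s)+\one_{t\leq s}\,\chi_e\,q_{ef}(s)\big)\,ds.
\end{align}
A second application of Lemma~\ref{LemmaCovariance} shows that for any $\varphi:\mathbb{Z}\rightarrow\mathbb{R}$
\begin{align}
\label{SecondKernel}
\Cov[\Gamma,\varphi(K)]=\E[\Lambda\,\nabla\varphi(K)],\qquad
\Lambda:=\sum_fc_f\chi_f\int_0^1\E[\Theta_{f,t}|\F_t]\,dt\geq0.
\end{align}
We have $\E\Lambda=\sum_fc_f\int_0^1\E[q_f(t)\Theta_{f,t}]\,dt$. For $t\leq s$, conditioning on $\F_s$ gives
\begin{align*}
\E[q_f(t)\chi_eq_{ef}(s)]=\E[q_f(t)q_e(s)q_{ef}(s)]=\E[q_f(t)q_e(s)\chi_{ef}].
\end{align*}
So each of the two terms in \eqref{BoundTheta} contributes at most $\E Q(\bar q)$ to $\E\Lambda$. Bounding $q_e$, $\chi_e$, and $\chi_f$ by $1$ instead yields a pointwise estimate. Altogether,
\begin{align}
\label{BoundLambda}
\E\Lambda\leq2\|\bar q\|_*^2,\qquad\Lambda\leq2\sum_{e,f}c_ec_f\int_0^1q_{ef}(t)\,dt.
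\end{align}

{\bf Step 3: Conclusion.}
Let $\psi$ be as in Lemma~\ref{LemmaStein}. Put $z_k:=(k-\E K)/\sigma$, and let $\varphi(k):=\sigma(\psi(z_k)-\psi(z_{k-1}))$ be the average of $\psi'$ over $[z_{k-1},z_k]$. By \eqref{Kernel} we have $\E[\hat K\psi(\hat K)]=\sigma^{-2}\E[\Gamma\varphi(K)]$. With \eqref{SecondKernel} and $\E\Gamma=\sigma^2$ this becomes
\begin{align*}
\E\phi(\hat K)-\E\phi(\mathcal{N})=\E\big[\psi'(z_K)-\varphi(K)\big]-\sigma^{-2}\E[\Lambda\nabla\varphi(K)].
\end{align*}
In case a) we have $|\psi'(z_k)-\varphi(k)|\leq1/\sigma$ and $|\nabla\varphi|\leq2/\sigma$, and the first bound in \eqref{BoundLambda} gives \eqref{AbstractW}. In case b) both $\sum_k|\psi'(z_k)-\varphi(k)|$ and $\sum_k|\nabla\varphi(k)|$ are at most the total variation of $\psi'$. The second bound in \eqref{BoundLambda} then gives \eqref{AbstractD}.
\end{proof}

\section{Multilevel estimates for the contact form}
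\label{SectionMultilevel}

The main estimate of the paper says that the averaged contact form is, up to an iterated logarithm, bounded by the diagonal form $|w|_c^2:=\sum_ec_ew_e^2$.

\begin{proposition}
\label{PropositionContact}
\begin{itemize}
\item[a)] For every finite graph with at most $n$ vertices, all finite rates $c_e\geq0$, and all deterministic weights $w_e\geq0$,
\begin{align*}
\E Q(w)\leq C\,\LL(n)\,|w|_c^2.
\end{align*}
\item[b)] Under (B), the constant weight $w\equiv1$ satisfies $\E Q(1)\leq C(\Delta)\mathcal{L}\mu$.
\end{itemize}
\end{proposition}

Fix $w$ and a number $y>0$. For $S\subset V$ we put
\begin{align*}
h(S):=\sum_{e\in E(S)}w_e(N_e-c_e),\quad
M(S):=\sum_{e\in E(S)}w_e^2(N_e+c_e),\quad
X(S):=\frac{h(S)^2}{M(S)+y^2}.
\end{align*}
The next lemma expresses square-root cancellation on all levels of cluster size at once. It involves the function $\omega(r):=\log(1+\log(1+r))$, which is increasing, concave, and subadditive, with $\omega(r)\leq r$.

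\begin{lemma}
\label{LemmaLevels}
For every deterministic $U\subset V$ we have
\begin{align*}
\E X(\cC(U))\leq8+8\,\E\,\omega\big(M(\cC(U))/y^2\big).
\end{align*}
\end{lemma}

\begin{proof}
We omit the argument $\cC(U)$. By Lemma~\ref{LemmaExploration} in the appendix, $\E\exp(\lambda h-\lambda^2M/2)\leq1$ for all real $\lambda$. Averaging in $\lambda$ against a centered Gaussian of variance $b^{-2}$ gives, for every $b>0$,
\begin{align}
\label{Mixture}
\E\bigg[\frac{b}{\sqrt{M+b^2}}\exp\Big(\frac{h^2}{2(M+b^2)}\Big)\bigg]\leq1.
\end{align}
Define the level $J\in\{0,1,2,\ldots\}$ by $4^Jy^2\leq M+y^2<4^{J+1}y^2$. On the event $\{J=j\}$, the choice $b=2^jy$ satisfies $M+b^2\leq5b^2$ and $M+b^2\leq2(M+y^2)$. Hence \eqref{Mixture} yields the same bound on every level,
\begin{align*}
\E[\one_{J=j}\exp(X/4)]\leq\sqrt5.
\end{align*}
Summing with the weights $(1+j)^{-2}$, we find
\begin{align*}
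\E\exp\big(X/4-2\log(1+J)\big)\leq\sqrt5\,\pi^2/6<\exp(2).
\end{align*}
The claim follows from Jensen's inequality and $J\leq\log(1+M/y^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropositionContact}]
{\bf Step 1: Two formulas for a second derivative.}
Let $\E_\tau$ denote the expectation for the rates $c_e(1+\tau w_e)$, where $|\tau|$ is small. For a bounded function $F$ of the counts $N=(N_e)$, differentiating the Poisson weights gives
\begin{align*}
\frac{d}{d\tau}\E_\tau F=\sum_ec_ew_e\,\E_\tau[F(N+\delta_e)-F(N)].
\end{align*}
Applying this twice and using \eqref{Differences}, we see that the second derivative of $\E_\tau K$ at $\tau=0$ equals $\E Q(w)$.

On the other hand, whether a given set $S$ is a cluster depends only on the counts in $E(S)$. Therefore
\begin{align*}
\E_\tau K=\sum_{\emptyset\neq S\subset V}\E\Big[\one_{S\text{ is a cluster}}\prod_{e\in E(S)}(1+\tau w_e)^{N_e}\exp(-\tau w_ec_e)\Big].
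\end{align*}
The second derivative of the product at $\tau=0$ is $h(S)^2-\sum_{e\in E(S)}w_e^2N_e$. Differentiation under the expectation is justified by the exponential moments of the $N_e$. With $\sum_S$ denoting from now on a sum over the clusters, we obtain
\begin{align}
\label{SecondDerivative}
\E Q(w)\leq\E\sum_Sh(S)^2=\E\sum_S\big(M(S)+y^2\big)X(S).
\end{align}

{\bf Step 2: Rooting the clusters at their edges.}
Let $A:=\max_{1\leq|U|\leq2}\E X(\cC(U))$. Exchanging the order of summation gives
\begin{align*}
\sum_SM(S)X(S)=\sum_ew_e^2(c_e+N_e)\sum_{S:\,e\in E(S)}X(S).
\end{align*}
Let $e$ have endpoints $x,x'$. The inner sum is at most $X(\cC(x))+X(\cC(x'))$, so the term containing $c_e$ has expectation at most $2c_ew_e^2A$.

For the term containing $N_e$ we use $\E[N_eF(N)]=c_e\E F(N+\delta_e)$. In the configuration $N+\delta_e$, the inner sum has a single term. It belongs to the set $\cC(\{x,x'\})$ of the configuration $N$, with $h$ increased by $w_e$ and $M$ increased by $w_e^2$. This term is at most $2X(\cC(\{x,x'\}))+2$. Consequently
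\begin{align}
\label{Rooting}
\E\sum_SM(S)X(S)\leq(4A+2)|w|_c^2.
\end{align}

{\bf Step 3: Proof of a).}
If $|w|_c=0$, then $Q(w)=0$. Otherwise choose $y^2:=|w|_c^2/n$. Since $\E M(\cC(U))\leq\E M(V)=2|w|_c^2$, Lemma~\ref{LemmaLevels} and Jensen's inequality give
\begin{align*}
A\leq8+8\,\omega(2n)\leq C\LL(n).
\end{align*}
Moreover, $y^2\,\E\sum_SX(S)\leq y^2\sum_{x\in V}\E X(\cC(x))\leq A|w|_c^2$. Together with \eqref{SecondDerivative} and \eqref{Rooting}, this proves a).

{\bf Step 4: Proof of b).}
Take $w\equiv1$ and $y=1$. A cluster $\{x\}$ has $h^2=(\sum_{e\ni x}c_e)^2\leq\Delta\sum_{e\ni x}c_e$. Every other cluster has $M\geq1$ and hence $h^2\leq2MX$. Thus $\E Q(1)\leq2\Delta\mu+2(4A+2)\mu$.

It remains to bound $A$. With sums over $e\in E(\cC(U))$, let $\xi:=(\log2\sum N_e-\sum c_e)_+$. Lemma~\ref{LemmaExploration} implies $\E\xi\leq1$. We also have
\begin{align*}
M(\cC(U))\leq3\sum c_e+2\xi\leq3\Delta|\cC(U)|+2\xi.
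\end{align*}
By subadditivity, $\E\,\omega(M(\cC(U)))\leq\sum_{x\in U}\E\,\omega(3\Delta|\cC(x)|)+2$. Lemma~\ref{LemmaLevels} now gives $A\leq C(\Delta)\mathcal{L}$.
\end{proof}

We will apply Proposition~\ref{PropositionContact} conditionally on $\F_t$, and the resulting estimate degenerates as $t\rightarrow1$. The following lemma shows that few clusters merge in a final time interval of inverse polylogarithmic length. Let
\begin{align*}
\rho(t):=\sum_ec_e\,\Prob[e\text{ joins two different }t\text{-clusters}].
\end{align*}

\begin{lemma}
\label{LemmaLate}
If $0<2\delta\leq(\log(3+n/\sigma^2))^{-8}$, then $\delta\rho(1-\delta)\leq12\sigma^2$.
\end{lemma}

\begin{proof}
Set $Z(s):=\E[K_{1-s}-K_1]$ for $s\in[0,1]$. Its derivative $Z'(s)=\rho(1-s)$ is nonnegative and nondecreasing, so $\delta\rho(1-\delta)\leq Z(2\delta)$. We prove $Z(2\delta)\leq12\sigma^2$.

Fix $s\in(0,1]$. For a $(1-s)$-cluster $S$, let $r_S$ be $s$ times the total rate of the edges leaving $S$. With sums over the $(1-s)$-clusters, we have
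\begin{align*}
\E\sum_Sr_S=2sZ'(s).
\end{align*}
Given $\F_{1-s}$, the set $S$ is still a cluster at time $1$ with probability $\exp(-r_S)$. This has two consequences.

First, every edge $e$ leaving $S$ has $q_e(1-s)\geq\exp(-r_S)$. Since each edge leaves at most two clusters and $\nu$ is nondecreasing,
\begin{align*}
\sigma^2\geq s\,\nu(1-s)\geq\frac12\,\E\sum_Sr_S\exp(-2r_S).
\end{align*}
Second, $K_{1-s}-K_1$ is at most the number of $(1-s)$-clusters that do not survive. Separating the cases $r_S\leq a$ and $r_S>a$, we find for every $a>0$
\begin{align}
\label{Differential}
Z(s)\leq\E\sum_S\min\{r_S,1\}\leq2\sigma^2\exp(2a)+\frac{2sZ'(s)}{a}.
\end{align}

We may assume $Z(2\delta)>4\sigma^2$. Then $Y(s):=\log(Z(s)/4\sigma^2)$ is positive on $[2\delta,1]$. For $a=Y(s)/2$, the first term on the right of \eqref{Differential} equals $Z(s)/2$, and we obtain $sY'(s)\geq Y(s)/8$. Hence $s^{-1/8}Y(s)$ is nondecreasing on $[2\delta,1]$. Using $Z(1)\leq n$, we conclude
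\begin{align*}
Y(2\delta)\leq(2\delta)^{1/8}Y(1)\leq(2\delta)^{1/8}\log(3+n/\sigma^2)\leq1,
\end{align*}
which gives $Z(2\delta)\leq12\sigma^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremGeneral}]
By \eqref{AbstractW}, it suffices to show
\begin{align}
\label{Goal}
\|\bar q\|_*^2\leq C\LL(n)\LL(n/\sigma^2)\,\sigma^2.
\end{align}

{\bf Step 1: Conditioning on an intermediate time.}
Fix $t<1$. Contract every $t$-cluster to a vertex and delete the loops. Given $\F_t$, the later points form a model of the same kind on this graph, with at most $n$ vertices and rates $(1-t)c_e$. Its indicators $\chi_{ef}$ agree with the original ones, and the deleted edges do not contribute to $Q$. Its contact form is thus $(1-t)^2Q$. Proposition~\ref{PropositionContact}a, applied conditionally, shows that all bounded nonnegative $\F_t$-measurable weights satisfy
\begin{align}
\label{Conditional}
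\|w\|_*^2\leq\frac{C\LL(n)}{1-t}\,\E\sum_ec_ew_e^2.
\end{align}

{\bf Step 2: Decomposition into levels.}
Let $m_0\geq1$ be the smallest integer for which $\delta:=2^{-m_0}$ satisfies the hypothesis of Lemma~\ref{LemmaLate}. Then $m_0\leq C\LL(n/\sigma^2)$. With $I_m:=[1-2^{-m},1-2^{-m-1})$ we write
\begin{align*}
\bar q=\sum_{m=0}^{m_0-1}\bar q^{\,m}+\bar q^{\,\mathrm{top}},\qquad
\bar q^{\,m}:=\int_{I_m}q(t)\,dt,\qquad
\bar q^{\,\mathrm{top}}:=\int_{1-\delta}^1q(t)\,dt.
\end{align*}

{\bf Step 3: The levels $m<m_0$.}
Put $\sigma_m^2:=\int_{I_m}\nu$. Minkowski's inequality, \eqref{Conditional} with $w=q(t)$, and the Cauchy--Schwarz inequality give
\begin{align*}
\|\bar q^{\,m}\|_*\leq C\LL(n)^{1/2}\int_{I_m}\Big(\frac{\nu(t)}{1-t}\Big)^{1/2}dt\leq C\LL(n)^{1/2}\sigma_m.
\end{align*}
Since $\sum_m\sigma_m^2\leq\sigma^2$, it follows that $\sum_{m<m_0}\|\bar q^{\,m}\|_*\leq C(m_0\LL(n))^{1/2}\sigma$.

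{\bf Step 4: The remaining levels.}
Let $w_e$ be the indicator that $e$ joins two different $(1-\delta)$-clusters. Then $0\leq\bar q^{\,\mathrm{top}}\leq\delta w$. By \eqref{Conditional} at time $1-\delta$ and Lemma~\ref{LemmaLate},
\begin{align*}
\|\bar q^{\,\mathrm{top}}\|_*^2\leq C\LL(n)\,\delta\rho(1-\delta)\leq C\LL(n)\,\sigma^2.
\end{align*}
Together with Step 3, this proves \eqref{Goal}.
\end{proof}

\section{Proof of the Results for Bounded Expected Degrees}

To use \eqref{AbstractD}, we need to know that $K$ remains spread out even when two given edges are required to join the same pair of clusters. We obtain this from vertices that are isolated or leaves: they affect $K$, but they do not affect the connections between other vertices.

\begin{proof}[Proof of Theorem~\ref{TheoremBounded}]
Constants in this proof may depend on $\Delta$.

{\bf Step 1} (Variance and Wasserstein distance).
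An endpoint of $e$ is isolated with probability at least $\exp(-\Delta)$, so $q_e(0)\geq\exp(-\Delta)$. Theorem~\ref{TheoremAbstract} yields
\begin{align*}
\exp(-2\Delta)\mu\leq\nu(0)\leq\sigma^2\leq\mu.
\end{align*}
The remaining assertions are trivial for bounded $\mu$, so we assume that $\mu$ is large. Since $\bar q\leq1$, estimate \eqref{AbstractW} and Proposition~\ref{PropositionContact}b give $\mathcal{W}_1\leq C\mathcal{L}/\sigma$.

{\bf Step 2} (Light vertices).
Fix $t\in[0,1]$. Let $\eta'$ arise from $\eta$ by replacing the points after time $t$ with an independent copy. Then
\begin{align}
\label{Resampling}
\E[q_{ef}(t)\one_{K=k}]=\Prob[\chi_{ef}(\eta')=1,\ K(\eta)=k].
\end{align}
Let $\zeta$ be the Poisson process of all points of $\eta$ and $\eta'$, each marked as common, belonging only to $\eta$, or belonging only to $\eta'$. Its rate on $e$ is $(2-t)c_e$.

Choose $V_0\subset V$ such that the edges between $V_0$ and $V\setminus V_0$ have total rate at least $\mu/2$. Such a set exists, since a uniformly random subset achieves $\mu/2$ on average. For $x\in V_0$, let $a_x\leq\Delta$ be the total rate of the edges from $x$ to $V\setminus V_0$. Call $x\in V_0$ \emph{light} if $\zeta$ has no point on the edges from $x$ to $V_0$ and at most one point on the edges from $x$ to $V\setminus V_0$.

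The sum $T:=\sum_{x\text{ light}}a_x$ satisfies $\E T\geq\exp(-2\Delta)\mu/2$. Adding a point to $\zeta$ decreases $T$ by an amount between $0$ and $2\Delta$, and $\zeta$ has total intensity at most $2\mu$. Lemma~\ref{LemmaWu}, applied to $-T$, shows that
\begin{align}
\label{ManyLight}
\Prob[T<c\mu]\leq\exp(-c\mu).
\end{align}

{\bf Step 3} (Conditional smoothing).
Let $\mathcal{G}$ be generated by the set of light vertices and by the points of $\zeta$ on edges with no light endpoint. Different vertices of $V_0$ have disjoint sets of edges to $V\setminus V_0$. Given $\mathcal{G}$, the configurations at the light vertices are therefore independent, each being a Poisson process conditioned to have at most one point.

Let $B_x$ be the indicator that the light vertex $x$ carries a point of $\eta$. Its conditional mean is $\theta_x=a_x/(1+(2-t)a_x)$, so that $\theta_x(1-\theta_x)\geq a_x/(1+2\Delta)^2$. In both $\eta$ and $\eta'$, a light vertex is either isolated or a leaf attached to $V\setminus V_0$. Consequently:
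\begin{itemize}
\item $K(\eta)+\sum_{x\text{ light}}B_x$ is $\mathcal{G}$-measurable;
\item $\chi_{ef}(\eta')$ is determined by $\mathcal{G}$ and by the configurations at the at most four light endpoints of $e$ and $f$.
\end{itemize}
On $\{T\geq c\mu\}$, the sum of the $B_x$ over the other light vertices has conditional variance at least $c\mu-1$. Using Lemma~\ref{LemmaBernoulli}, \eqref{ManyLight}, and the fact that $\eta'$ has the law of $\eta$, we get
\begin{align}
\label{Smoothing}
\Prob[\chi_{ef}(\eta')=1,\ K(\eta)=k]\leq C\mu^{-1/2}\,\E\chi_{ef}+\exp(-c\mu),
\end{align}
uniformly in $t$ and $k$. The same conditioning gives
\begin{align}
\label{Fourier}
\Prob[K=k]\leq C\mu^{-1/2},\qquad
|\E\exp(i\xi K)|\leq\exp(-c\mu\xi^2)+\exp(-c\mu)\quad\text{for }|\xi|\leq\pi.
\end{align}

{\bf Step 4} (Conclusion).
Inserting \eqref{Resampling}, \eqref{Smoothing}, and \eqref{Fourier} into \eqref{AbstractD}, we obtain from Proposition~\ref{PropositionContact}b
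\begin{align*}
\mathcal{D}\leq C\mu^{-1/2}+\frac{C}{\mu}\Big(\mu^{-1/2}\,\E Q(1)+\mu^2\exp(-c\mu)\Big)\leq\frac{C\mathcal{L}}{\sigma}.
\end{align*}
This proves \eqref{BerryEsseen}.

By Fourier inversion, the left-hand side of \eqref{LocalLimit} is at most
\begin{align*}
\int_{|\tau|\leq\pi\sigma}\big|\E\exp(i\tau\hat K)-\exp(-\tau^2/2)\big|\,d\tau+\int_{|\tau|>\pi\sigma}\exp(-\tau^2/2)\,d\tau.
\end{align*}
For $|\tau|\leq C_0\sqrt{\log\sigma}$ we bound the first integrand by $2|\tau|\mathcal{W}_1$, which contributes at most $C\mathcal{W}_1\log\sigma$. If $C_0$ is large enough, the second estimate in \eqref{Fourier} shows that everything else contributes at most $C/\sigma$. This proves \eqref{LocalLimit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorollaryLattice}]
Assumption (B) holds with $\Delta=2d\log(1/\varepsilon)$, and $\mu$ is comparable to $R^d$. The first claim thus follows from Theorem~\ref{TheoremBounded}.

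For $p\leq p_c$, the size of a cluster in the box is stochastically dominated by that of the critical cluster in $\mathbb{Z}^d$. Hence $\mathcal{L}\leq\E_{p_c}[\LL(|\cC(0)|)]$. A bound $\Prob_{p_c}[|\cC(0)|\geq k]\leq Ck^{-\alpha}$ with $\alpha>0$ is known for $d=2$ \cite{Kesten} and for $d\geq11$ \cite{BarskyAizenman,FitznerHofstad}, so this expectation is finite in those dimensions. The matching lower bounds are \eqref{LowerBound}.
\end{proof}

\appendix

\section{Concentration inequalities}

We use the notation of Section~\ref{SectionMultilevel}.

\begin{lemma}
\label{LemmaExploration}
Let $U\subset V$, and let $\gamma_e:\{0,1,2,\ldots\}\rightarrow[0,\infty)$ be functions with $\E\gamma_e(N_e)\leq1$. Then
\begin{align*}
\E\prod_{e\in E(\cC(U))}\gamma_e(N_e)\leq1.
\end{align*}
In particular, for all $\lambda\in\mathbb{R}$,
\begin{align*}
\E\exp\Big(\lambda h(\cC(U))-\frac{\lambda^2}{2}M(\cC(U))\Big)\leq1,
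\qquad
\E\prod_{e\in E(\cC(U))}2^{N_e}\exp(-c_e)\leq1.
\end{align*}
\end{lemma}

\begin{proof}
Order the edges and start with $U$ as the set of discovered vertices. As long as some unexamined edge has a discovered endpoint, reveal $N_e$ for the first such edge. If $N_e\geq1$, declare both of its endpoints discovered. This procedure stops after at most $|E|$ steps, and the examined edges are then exactly those in $E(\cC(U))$. The running product of the $\gamma_e(N_e)$ is a nonnegative supermartingale, which proves the first claim.

The last inequality follows from $\E2^{N_e}=\exp(c_e)$. For the other one, put $a=\lambda w_e$ and note that
\begin{align*}
\E\exp\Big(a(N_e-c_e)-\frac{a^2}{2}(N_e+c_e)\Big)
=\exp\Big(c_e\Big(\exp\big(a-\tfrac{a^2}{2}\big)-1-a-\frac{a^2}{2}\Big)\Big).
\end{align*}
This is at most $1$, because $\exp(a-a^2/2)\leq1+a$ for $a\geq0$ and $\exp(a)\leq1+a+a^2/2$ for $a\leq0$.
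\end{proof}

The next inequality is due to Wu \cite[Proposition~3.1]{Wu}.

\begin{lemma}
\label{LemmaWu}
Let $F$ be an integrable function of a Poisson process with intensity measure $m$, and let $D_zF$ be its change when the point $z$ is added. If $D_zF\leq\beta$ and $\int(D_zF)^2\,m(dz)\leq\alpha^2$ for constants $\alpha,\beta>0$, then for all $r>0$
\begin{align*}
\Prob[F-\E F>r]\leq\exp\Big(-\frac{r}{2\beta}\log\Big(1+\frac{\beta r}{\alpha^2}\Big)\Big).
\end{align*}
\end{lemma}

\begin{lemma}
\label{LemmaBernoulli}
Let $B$ be a sum of independent Bernoulli variables with $\Var B=v>0$. Then $|\E\exp(i\xi B)|\leq\exp(-2v\xi^2/\pi^2)$ for $|\xi|\leq\pi$, and $\sup_k\Prob[B=k]\leq Cv^{-1/2}$.
\end{lemma}

\begin{proof}
For a summand with mean $\theta$, the squared modulus of the characteristic function is
\begin{align*}
1-4\theta(1-\theta)\sin^2(\xi/2)\leq\exp\big(-4\theta(1-\theta)\xi^2/\pi^2\big).
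\end{align*}
Multiplying over the summands gives the first bound, and Fourier inversion gives the second.
\end{proof}

\end{document}
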